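\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\newcommand\on{\operatorname}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\Lie{\on{Lie}}
\newcommand\hh{\hat h}

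\begin{document}

\title[Restrictions on small points]{Restrictions on small points of abelian varieties, uniformly in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a complex curve of gonality $d$, and $A$ a simple, non-constant abelian variety over $K$ of dimension $g$ and Faltings height $h(A)$. We show that at most $(Cd)^{8g}$ points of $A(K)$ have N\'eron--Tate height $\leq h(A)/(g^2(Cd)^8)$, where $C=2^{17}$. The same argument gives the Lang--Silverman inequality with constant $(Cd)^{-25g}$. We deduce a bound on torsion whose shape is optimal in both $g$ and $d$, and restrictions on the monodromy of abelian schemes which depend on the gonality alone.

The proof rests on a multiplicity estimate for abelian varieties which loses only a constant factor per dimension.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
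\tableofcontents

\section{Introduction}

Let $X$ be a smooth, projective, connected curve over $\C$, with function field $K$ and gonality $d$. Two kinds of uniformity are known for the monodromy of an abelian variety $A/K$. Litt \cite{Litt} showed that non-trivial monodromy cannot be trivial modulo a high power of $\ell$. His bound is independent of $\dim A$, but depends on the arithmetic of $X$ and of the points of bad reduction. Looper and Yap \cite{LY} proved the geometric torsion conjecture, which motivated Litt's work, together with the Lang--Silverman conjecture on points of small height. Their bounds depend on $X$ only through $d$, but they depend on $\dim A$, and the known explicit versions grow very quickly with it. In this paper we obtain both kinds of uniformity at once.

\subsection{Main results: small points, torsion and monodromy}
Write $h(A)$ for the stable Faltings height of $A$. For a symmetric ample line bundle $L$, write $\hh_L$ for the N\'eron--Tate height and $\chi(L)\geq 1$ for $h^0(A,L)$. Both heights are taken relative to $K$. Our main result is:

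\begin{theorem}\label{main}
Let $A/K$ be a $K$-simple, non-constant abelian variety of dimension $g$, and $L$ a symmetric ample line bundle on $A$. Then
$$\#\left\{P\in A(K)\ :\ \hh_L(P)\leq \frac{\chi(L)^{1/g}\,h(A)}{g^2\,(2^{17}d)^8}\right\}\ \leq\ (2^{17}d)^{8g}.$$
\end{theorem}

Nothing is assumed about the reduction of $A$ or the degree of $L$. Note that the height threshold is polynomial in $g$ as well as in $d$. For a single point we can drop the simplicity of $A$.

\begin{theorem}\label{LS}
Let $A/K$ be any abelian variety of dimension $g\geq 1$, and $L$ a symmetric ample line bundle on $A$. If $P\in A(K)$ generates a Zariski-dense subgroup, then
$$\hh_L(P)\geq (2^{17}d)^{-25g}\,h(A).$$
\end{theorem}

Applied to points of height zero, Theorem \ref{main} gives:

\begin{corollary}\label{torsion}
If $A/K$ has dimension $g$ and trivial $K/\C$-trace, then
$$\#A(K)_{\on{tors}}\leq (2^{17}d)^{8g}.$$
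\end{corollary}

Only the numbers $2^{17}$ and $8$ can be improved here; see Section \ref{sharp}. Because the bound is exponential in $g$, it has a consequence in which $g$ does not appear.

\begin{corollary}\label{monodromy}
Let $A$ be an abelian scheme, of any dimension, over a dense open subset $U\subset X$, and suppose that its monodromy representation $\rho$ on $H_1(A_x,\Z)$ is non-trivial. Let $\mathscr I\subset \Z[\pi_1(U,x)]$ be the augmentation ideal. If $\rho(\mathscr I^m)\equiv 0 \bmod n$ for positive integers $m,n$, then
$$n\leq (2^{17}d)^{4m}.$$
\end{corollary}

The case $m=1$ bounds full level structures. When the $\ell$-adic monodromy is pro-$\ell$, letting $m$ grow bounds the invariant $r_0$ of \cite[Section 6]{Litt}:
$$r_0(\rho\otimes\Z_\ell)\leq \frac{4\log(2^{17}d)}{\log \ell}.$$
This depends only on $d$ and $\ell$, and tends to zero as $\ell\to\infty$. The closing question of \cite{Litt} asks for a bound with these two features in a different setting, that of Frobenius eigenvectors over finite fields. We do not answer that question: our results concern abelian varieties in characteristic zero only.

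\subsection{Main results: methods and proofs}
The proof has three steps. We normalize $L$ so that $\chi(L)=1$, and let $\Sigma$ be a large set of points of small height.

\emph{Step 1 (Section \ref{zero-section}).} We bound the order to which a theta function can vanish on $\Sigma+\cdots+\Sigma$ (Theorem \ref{zero}). The classical multiplicity estimates use B\'ezout's theorem, and so involve $L^g=g!\,\chi(L)$. We count sections instead, using vanishing theorems and subadjunction. This replaces $g!$ by $3^g$.

\emph{Step 2 (Section \ref{fibre-section}).} Suppose that $\Sigma$ specializes into a proper subgroup of a fibre of the N\'eron model. Then most theta functions are small near $\Sigma$ at that place. Together with Step 1, this bounds the number of such fibres in terms of $h(A)$ (Theorem \ref{fibres}). Applying the same estimate to the dual of $A$ eliminates the component groups and the degree of the polarization. In particular, the conductor of $A$ is a small fraction of $h(A)$.

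\emph{Step 3 (Sections \ref{arakelov-section} and \ref{applications}).} Choose $\pi:X\to\PP^1$ of degree $d$. Over the curve $X\times_{\PP^1}X$ we have the family $A_x\times A_y$, and $\Sigma$ specializes into the diagonal at each ramification point of $\pi$. By Step 2, this forces $A$ to descend along $\pi$ near these points, up to an error of small rank. A form of the Arakelov inequality (Proposition \ref{arakelov}) then gives $h(A)=0$.

\subsection{Comparison to existing results}
Nadel \cite{Nadel} and Hwang--To \cite{HT06} bounded full level structures in terms of $g$ and the genus or gonality of $X$; see also Brunebarbe \cite{Bru}. Bakker--Tsimerman \cite{BT} proved the geometric torsion conjecture for real multiplication. The bounds of Litt \cite{Litt} and Kadets--Litt \cite{KL} are independent of the rank and apply in every weight, but depend on the punctured curve.

The theorems of Looper--Yap \cite{LY} are not explicit. Gao--Gu \cite{GG} gave explicit versions. In terms of the gonality, their torsion bound is triply exponential in $gd$, and is $\exp(O(g^3d^3))$ when no factor of $A$ has good reduction everywhere. The inverse of their Lang--Silverman constant is triply exponential in $gd^2$. They also prove bounds which are polynomial in the genus of $X$, with constants $\exp(O(g^3))$; for torsion these exclude factors with good reduction everywhere, a case then treated by Huang \cite{Huang}. In Theorem \ref{LS} and Corollary \ref{torsion} the corresponding quantities are $\exp(O(g\log 2d))$.

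Several of our ingredients have a history. The idea of playing the reduction of rational points against the Arakelov inequality is due to Hindry--Silverman \cite{HS}, and in higher dimension to \cite{LY}. Step 2 is closest to \cite{GG}, which combines auxiliary sections, a zero estimate, and Edixhoven's description of the N\'eron model; we phrase it using Bost's slope method \cite{Bost}. The chain of subvarieties in Step 1 is the one used by Philippon \cite{Phi} and Nakamaye \cite{Nak}. Vanishing theorems were applied to singularities of divisors on abelian varieties by Koll\'ar \cite{Kol} and Ein--Lazarsfeld \cite{EL}, and together with subadjunction by Jiang--Liu \cite{JL}. The use of $X\times_{\PP^1}X$ to exploit gonality comes from Hwang--To \cite{HT12}.

\subsection{Notation}
For $v\in X$, we let $K_v$ be the completion of $K$ and $\cO_v$ its ring of integers. We give a uniformizer of $K_v$ absolute value $e^{-1}$, and extend this to $\overline{K_v}$. On a finite cover $X'\to X$, degrees and sums over places are normalized by dividing by the degree of the cover, unless we say that $X'$ is the new base curve. We write $t_x$ for translation by $x$, and $k\Sigma$ for the set of sums of $k$ elements of $\Sigma$.

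\subsection{Guide to the paper}
Section \ref{prelim} collects facts on polarizations and N\'eron models. Section \ref{zero-section} uses only the definitions in Section \ref{degrees}. A reader willing to accept Theorem \ref{fibres} and Proposition \ref{arakelov} can pass directly from Section \ref{prelim} to Section \ref{applications}.

\section{Preliminaries on abelian varieties}\label{prelim}

\subsection{Degrees of subvarieties and quotients}\label{degrees}
By a \emph{polarization} of $A$ we mean an ample class $L\in \on{NS}(A)\otimes\R$, and we put $\chi(A)=L^g/g!$, with $\chi(0)=1$. The height $\hh_L$ extends linearly to such classes.

Over $\C$, write $A=V/\Lambda$. Then $L$ gives a symplectic form $\psi$ and a Euclidean metric on $V$. They have the same volume form, and $\chi(A)$ is the covolume of $\Lambda$. Subvarieties are polarized by restriction. If $A\to Q$ is surjective, we polarize $Q$ by identifying $H_1(Q,\R)$ with the orthogonal complement of the kernel. Thus $\chi(A/B)=\chi(A)/\chi(B)$ for an abelian subvariety $B$. We polarize the dual as $A^\vee=V/\Lambda^\vee$, where $\Lambda^\vee$ is the $\psi$-dual lattice. These constructions are algebraic, and we use them over $K$ and $\bar K$ as well.

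For abelian subvarieties $B_1,B_2$, the isogeny $B_1/(B_1\cap B_2)^0\to (B_1+B_2)/B_2$ does not increase lengths. Hence
\begin{equation}\label{submodular}
\chi(B_1+B_2)\cdot\chi((B_1\cap B_2)^0)\cdot\#\pi_0(B_1\cap B_2)\leq \chi(B_1)\chi(B_2).
\end{equation}
Only finitely many $B$ have $\chi(B)$ below a given bound.

\begin{defn}
Let $A\neq 0$ be polarized, and $\Sigma$ a finite non-empty set of points of $A$. Set
$$\mu_+(A,\Sigma)=\max_{B\neq A}\left(\frac{\chi(A/B)}{\#(\Sigma \bmod B)}\right)^{1/\dim (A/B)},\qquad \mu_-(A)=\min_{B\neq 0}\chi(B)^{1/\dim B},$$
where $B$ runs over abelian subvarieties defined over an algebraic closure. Put $\mu_+(A)=\mu_+(A,\{0\})$. We call $A$ \emph{balanced} if $\chi(A)=1$ and $\chi(B)\geq 1$ for all $B$; equivalently, if $\mu_+(A)=\mu_-(A)=1$.
\end{defn}

Duality exchanges subvarieties and quotients, so $\mu_\pm(A^\vee)=1/\mu_\mp(A)$. By \eqref{submodular}, if $B$ and $A/B$ are balanced then so is $A$.

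The next lemma adapts the canonical filtration of a lattice \cite{Gra} to a pair $(A,\Sigma)$.

\begin{lemma}\label{HN}
Let $A/K$ be polarized, $\Sigma\subset A(K)$ finite and non-empty, and $\varepsilon>0$. There is an abelian subvariety $B$, defined over $K$, such that $\Sigma'=(\Sigma-\Sigma)\cap B$ satisfies:
\begin{enumerate}
\item $\mu_+(B,\Sigma')\leq\varepsilon$, if $B\neq 0$;
\item $\mu_-(A/B)\geq \varepsilon$, if $B\neq A$;
\item $\#\Sigma'\geq \#\Sigma\cdot\varepsilon^{\dim (A/B)}/\chi(A/B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi$ be a uniformly random element of $\Sigma$. For $B\subset A_{\bar K}$, let $H_B$ be the Shannon entropy of $\xi \bmod B$, and put
$$\varphi(B)=\log\chi(B)+H_B-\dim B\cdot\log\varepsilon.$$
The variables $\xi\bmod B_1$ and $\xi \bmod B_2$ together determine $\xi$ modulo $B_1\cap B_2$, and each determines $\xi$ modulo $B_1+B_2$. So submodularity of entropy gives
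$$H_{B_1+B_2}+H_{(B_1\cap B_2)^0}\leq H_{B_1}+H_{B_2}+\log\#\pi_0(B_1\cap B_2).$$
With \eqref{submodular}, this shows that $\varphi$ is submodular. Hence a sum of minimizers of $\varphi$ is a minimizer. Let $B$ be the largest minimizer. It is defined over $K$, since $\varphi$ is Galois-invariant.

If $B'\subset B$, then $H_{B'}-H_B$ is the entropy of $\xi\bmod B'$ given $\xi\bmod B$. It is therefore at most $\log\#(\Sigma'\bmod B')$, and $\varphi(B)\leq\varphi(B')$ gives (1). If $B''\supset B$, then $H_{B''}\leq H_B$, and $\varphi(B)\leq\varphi(B'')$ gives (2). Finally $\log\#\Sigma'\geq \log\#\Sigma-H_B$, and $\varphi(B)\leq\varphi(A)$ gives (3).
\end{proof}

\begin{corollary}\label{simple}
If $A$ is $K$-simple of dimension $g$ and $\chi(A)=1$, then $\mu_+(A,\Sigma)\leq(\#\Sigma)^{-1/g}$ for every finite non-empty $\Sigma\subset A(K)$. In particular $A$ is balanced.
\end{corollary}

\begin{proof}
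Take $\varepsilon=(\#\Sigma)^{-1/g}$ in the proof above, so that $\varphi(0)=\varphi(A)$. The largest minimizer is $0$ or $A$, so $\varphi(A)\leq\varphi(B)$ for all $B$. Now use $H_B\leq\log\#(\Sigma\bmod B)$.
\end{proof}

\begin{corollary}\label{rebalance}
If $(A,L)$ satisfies $\mu_-(A)\geq 1$, then $A$ has a balanced polarization $L'$ with $L-L'$ nef.
\end{corollary}

\begin{proof}
Take $\Sigma=\{0\}$ and $\varepsilon=\mu_-(A)$. The largest minimizer $B$ is non-zero and is balanced for $\varepsilon^{-1}L$. If $B=A$ we are done. Otherwise $\mu_-(A/B)\geq1$, and by induction $A/B$ has a smaller, balanced polarization. Use this polarization on the orthogonal complement of $B$, and $\varepsilon^{-1}L$ on $B$.
\end{proof}

\subsection{N\'eron models}\label{neron}
Let $A/K$ be polarized, and let $\cN$ be the identity component of its N\'eron model over $X$. We recall its local structure from \cite[Exp.~IX]{SGA7} and \cite{Edi}.

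Fix $v\in X$. Write $V/\Lambda$ for a nearby complex fibre and $\gamma$ for the local monodromy. Choose $m$ with $\gamma^m$ unipotent, and put $N=(\gamma^m-1)/m$. Then $N^2=0$, and
$$q(Ny)=|\psi(y,Ny)|$$
is a positive definite quadratic form on $NV$, the monodromy pairing. The fibre $\cN_v$ is an extension of an abelian variety $C_v=C_v(A)$ by the product of a torus $T_v$ and a vector group. Let $r_v$ and $u_v$ be the dimensions of the last two. With $W_v=NV\cap V^\gamma$, we have
$$H_1(\cN_v,\Z)=\Lambda\cap V^\gamma,\qquad H_1(T_v,\Z)=\Lambda\cap W_v,$$
and $\psi$ induces a polarization of $C_v$. The component group $\Phi_v$ is isomorphic to the torsion of $\Lambda/(\gamma-1)\Lambda$. The conductor of $A$ is
$$c(A)=\sum_v f_v,\qquad f_v=\on{rank}(\gamma-1)=r_v+2u_v.$$
Both $c(A)$ and $h(A)$ are non-negative, additive in products, and invariant under isogeny.

Let $\cA$ be the identity component of the N\'eron model over an extension of $K_v$ where $A$ is semistable. The natural map $\cN\to\cA$ identifies $\cN_v$ modulo its vector part with a subgroup of the special fibre of $\cA$. By \cite[Theorem 4.2]{Edi}, $\Lie\cN$ is the module of inertia invariants in $\Lie\cA$. So, with $t$ a uniformizer of $K_v$, there is a basis $\partial_1,\dots,\partial_g$ of $\Lie\cA$ such that
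\begin{equation}\label{jumps}
t^{\alpha_1}\partial_1,\dots,t^{\alpha_g}\partial_g\quad\text{is a basis of }\Lie\cN,\qquad 0\leq\alpha_j<1.
\end{equation}
Exactly $u_v$ of the $\alpha_j$ are non-zero, and the eigenvalues of $\gamma$ are the $e^{\pm2\pi i\alpha_j}$. Write $V=V^1\oplus V'$, where $V^1$ is the generalized $1$-eigenspace of $\gamma$. Since $\det(\gamma-1\mid V')$ is a non-zero integer,
\begin{equation}\label{alpha}
\prod_{\alpha_j\neq0}2\pi\alpha_j\ \geq\ |\det(\gamma-1\mid V')|^{1/2}\ \geq\ 1.
\end{equation}

Finally, define
$$\delta_v(A)=\frac{\chi(A)}{\chi(C_v)\cdot\on{covol}_q(\Lambda\cap W_v)}.$$
For example, an elliptic curve of type $I_m$ with $\chi=1$ has $\delta_v=\sqrt m$.

\begin{lemma}\label{duality}
We have $\#\Phi_v\leq 2^{f_v}\,\delta_v(A)\,\delta_v(A^\vee)$.
\end{lemma}

\begin{proof}
Give $V^\gamma$ the product of the $q$-volume on $W_v$ and the symplectic volume on $V^\gamma/W_v$. For the quotient volume on $V/V^\gamma$, the images of $\Lambda$ and $\Lambda^\vee$ have covolumes $\delta_v(A)$ and $\delta_v(A^\vee)$. The pairing $b(x,y)=\psi((\gamma-1)x,y)$ between these two lattices has determinant $\pm\#\Phi_v$.

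Now $V/V^\gamma=V^1/V^\gamma\oplus V'$. The first summand is $\psi$-dual to $W_v$, so its volume is that of the form dual to $q$, which is $\pm b$. The second has the symplectic volume. So the determinant of $b$ with respect to the quotient volume is $\pm\det(\gamma-1\mid V')$. This has absolute value at most $2^{f_v}$.
\end{proof}

\section{A multiplicity estimate}\label{zero-section}

In this section we work over $\C$. The results apply over $\bar K$, which is isomorphic to $\C$.

\subsection{Counting components of non-klt loci}
We use multiplier ideals $\cJ$ as in \cite[Chapter 9]{Laz}, and write $Z(\cJ)$ for the zero set. We need three facts.

\begin{enumerate}
\item[(F1)] Let $\cF\neq0$ be a coherent sheaf on an abelian variety with $H^i(\cF\otimes P)=0$ for all $i>0$ and all $P\in\on{Pic}^0$. Then $H^0(\cF)\neq0$. Indeed $h^0(\cF\otimes P)$ is independent of $P$, and the Fourier--Mukai transform is an equivalence.
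\item[(F2)] Let $W$ be a subvariety of an abelian variety with trivial stabilizer, and $\tilde W$ a connected \'etale cover of degree $\delta$ of a resolution of $W$. Then $h^0(K_{\tilde W})\geq\delta$. Indeed $W$ is of general type \cite[Theorem 10.9]{Ueno}, so $\chi(\omega)\geq1$ on a resolution by \cite{GL} and \cite[Theorem 3]{EL}. The Euler characteristic is multiplicative in \'etale covers, and $h^0(\omega)\geq\chi(\omega)$ by generic vanishing \cite{GL} and semicontinuity.
\item[(F3)] (Subadjunction; \cite{Kaw}, \cite[Theorem 1.1]{FH}.) Let $D$ be an effective $\Q$-divisor on a smooth projective variety $Z$. Let $W$ be a log canonical centre of $(Z,D)$, the pair being log canonical at the generic point of $W$. On the normalization $W^\nu$, the class $(K_Z+D)|_{W^\nu}-K_{W^\nu}$ is the sum of an effective divisor and the push-forward of a nef divisor from a resolution.
\end{enumerate}

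\begin{lemma}\label{count}
Let $M$ be a line bundle on an abelian variety $A$, and $D$ an effective $\Q$-divisor with $M-D$ ample. Let $W_1,\dots,W_n$ be distinct irreducible components of $Z(\cJ(D))$, with resolutions $\tilde W_i$. Then
$$\sum_{i=1}^n h^0(K_{\tilde W_i})\leq h^0(A,3M).$$
\end{lemma}

\begin{proof}
Let $W=W_i$. We first show that
\begin{equation}\label{twoM}
h^0(K_{\tilde W})\leq h^0(W^\nu,2M).
\end{equation}
This is clear if $W$ is a point. In general, let $c\leq1$ be the log canonical threshold of $D$ at the generic point of $W$. As $W$ is a component of $Z(\cJ(D))$, it is a log canonical centre of $(A,cD)$. Since $M-cD$ is ample, (F3) gives a resolution $\tilde W$ and an effective divisor $E'$, exceptional over $W^\nu$, such that
$$G=2(M-K_{\tilde W})+E'$$
is big. Write $G$ as an ample $\Q$-divisor plus an effective $\Q$-divisor $\Delta$. By Nadel vanishing, in its absolute and relative forms, the push-forward of $\cO(K_{\tilde W}+G)\otimes\cJ(\Delta)$ to $A$ satisfies the hypothesis of (F1). So $2M+E'-K_{\tilde W}$ has a non-zero section. Multiplication by it embeds $H^0(K_{\tilde W})$ in $H^0(\tilde W,2M+E')=H^0(W^\nu,2M)$. This proves \eqref{twoM}.

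Now let $f:Y\to A$ be a log resolution of $D$ obtained by blowing up. Add to $f^*D$ a small effective $\Q$-divisor, supported on $f^*D$ and the exceptional locus, to get a $\Q$-divisor $F$ such that:
\begin{itemize}
\item $\lfloor F\rfloor=\lfloor f^*D\rfloor$, and $f^*M-F$ is ample;
\item for each $s\in(0,1]$, at most one component of $sF$ has integral coefficient.
\end{itemize}
The ideals $\cJ_s=f_*\cO_Y(K_Y-\lfloor sF\rfloor)$ decrease from $\cO_A$ to $\cJ(D)$. For $0<s\leq1$ the class $f^*M-sF$ is ample. So by Kawamata--Viehweg vanishing the higher direct images vanish, and $\cJ_s\otimes M^j\otimes P$ has no higher cohomology for $j\geq1$ and $P\in\on{Pic}^0(A)$.

Consider a value $s$ at which $\cJ_s$ jumps, and let $E$ be the component of $sF$ with integral coefficient. For small $\eta>0$, the quotient $\cF_s=\cJ_{s-\eta}/\cJ_s$ is the push-forward of a line bundle on $E$. The sheaves $\cF_s\otimes M^j\otimes P$ have no higher cohomology either. Thus
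$$h^0(A,3M)\geq\sum_s h^0(\cF_s\otimes M^3).$$

Let $s_i$ be the least $s$ with $W_i\subset Z(\cJ_s)$, and $E_i$ the corresponding divisor. The support of $\cF_{s_i}$ is the irreducible set $f(E_i)$. It contains $W_i$ and lies in $Z(\cJ(D))$, so it equals $W_i$. In particular the $s_i$ are distinct. By (F1), $\cF_{s_i}\otimes M$ has a non-zero section, which is a section of a line bundle on $E_i$. Multiplying it by sections pulled back along $E_i\to W_i^\nu$ gives $h^0(\cF_{s_i}\otimes M^3)\geq h^0(W_i^\nu,2M)$. Now apply \eqref{twoM}.
\end{proof}

\subsection{The estimate}
Let $z_1,\dots,z_g$ be linear coordinates on $\Lie A$, and let $a_1,\dots,a_g$ be positive real numbers. Let $\theta$ be a section of a line bundle and $x\in A$. Expand $t_x^*\theta$ at the origin in the $z_i$, using the exponential map and any local trivialization. We let $\on{ord}_x\theta$ be the least value of $\sum a_i\beta_i$ over the monomials $z^\beta$ that occur.

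\begin{theorem}\label{zero}
Let $L$ be an ample line bundle on an abelian variety $A$ of dimension $g\geq1$, and $\Sigma\subset A$ a finite set containing $0$. For each non-zero $\theta\in H^0(A,L)$ there is $x\in g\Sigma$ with
$$\on{ord}_x\theta\leq 3\,\mu_+(A,\Sigma)\sum_i a_i.$$
\end{theorem}

\begin{proof}
Let $w=\min_{x\in g\Sigma}\on{ord}_x\theta$; we may assume $w>0$. Choose rational numbers $\lambda>\kappa>\sum a_i/w$. It suffices to show that $3\lambda\,\mu_+(A,\Sigma)\geq1$.

For $0\leq k\leq g$, let $\mathfrak a_k$ be the ideal generated by the $t_x^*\theta$ with $x\in k\Sigma$, and let $Z_k=Z(\cJ(\mathfrak a_k^\kappa))$. For $\sigma\in\Sigma$ we have $t_\sigma^*\mathfrak a_k\subset\mathfrak a_{k+1}$, so $Z_{k+1}+\sigma\subset Z_k$. Near the origin, $\mathfrak a_g$ lies in the ideal generated by the monomials of weight at least $w$. As $\kappa w>\sum a_i$, this gives $0\in Z_g$ \cite[Theorem 9.3.27]{Laz}. Hence
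$$g-1\geq\dim Z_0\geq\dots\geq\dim Z_g\geq0,$$
and $\dim Z_k=\dim Z_{k+1}$ for some $k$. Let $W$ be a component of $Z_{k+1}$ of this dimension. The translates $W+\sigma$, for $\sigma\in\Sigma$, are components of $Z_k$ of maximal dimension. Let $G$ be the stabilizer of $W$, let $B=G^0\neq A$, and put $b=\dim (A/B)$. The number $n$ of distinct translates satisfies
\begin{equation}\label{translates}
n\cdot\#(G/B)\geq\#(\Sigma\bmod B).
\end{equation}

The sheaf $\mathfrak a_k^j\otimes L^{j+2}$ is a quotient of a sum of line bundles algebraically equivalent to $L^2$, so it is globally generated. Take $j$ large, and let $D$ be $\kappa/j$ times the divisor of a general section. Then $\lambda L-D$ is ample and $\cJ(D)=\cJ(\mathfrak a_k^\kappa)$ \cite[Proposition 9.2.26]{Laz}.

Let $B'$ be the abelian subvariety orthogonal to $B$. Choose $m$ so that $M=\lambda m^2L|_{B'}$ is an integral class. For general $y\in B$, define $\iota:B'\to A$ by $\iota(z)=y+mz$. Multiplier ideals commute with \'etale pull-back and with restriction to a general fibre \cite[Section 9.5]{Laz}. So $Z(\cJ(\iota^*D))=\iota^{-1}(Z_k)$, and this set has dimension $\dim W-\dim B$.

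The composite $B'\to A\to A/G$ is an isogeny of degree
$$\delta=m^{2b}\cdot\#(B\cap B')\cdot\#(G/B).$$
The set $\iota^{-1}(W+\sigma)$ is the preimage under this isogeny of a translate of $W/G$, which has trivial stabilizer. Its components are components of $Z(\cJ(\iota^*D))$. By (F2), their geometric genera add up to at least $\delta$. As $M-\iota^*D$ is ample, Lemma \ref{count} gives
$$n\delta\leq h^0(B',3M)=(3\lambda m^2)^b\chi(B')=(3\lambda m^2)^b\cdot\#(B\cap B')\cdot\chi(A/B).$$
By \eqref{translates}, we obtain $\#(\Sigma\bmod B)\leq(3\lambda)^b\chi(A/B)$, as required.
\end{proof}

\section{Quotients of special fibres}\label{fibre-section}

\subsection{Statement and set-up}
Put $C_0=2^9$. The following is our main technical result. It makes no reference to the gonality, and we will apply it over several base curves.

\begin{theorem}\label{fibres}
Let $A/K$ be polarized, of dimension $g\geq1$, and let $\Sigma\subset A(K)$ be a finite set containing $0$. Let $\mu,\nu,h$ be real numbers with
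$$\mu\geq\mu_+(A,\Sigma),\qquad 0<\nu\leq\mu_-(A),\qquad h\geq h(A),\qquad g^2\max_{P\in\Sigma}\hh_L(P)\leq\mu h.$$
For each $v\in X$, let $C_v(A)\to Q_v$ be a surjection of abelian varieties, with $Q_v=0$ for almost all $v$. Suppose that every point of $\langle\Sigma\rangle\cap\cN(\cO_v)$ maps to zero in $Q_v$. Put $\varrho=\sum_v\dim Q_v$. Then for every real $s\geq1$,
$$\sum_v\log\chi(Q_v)\ \leq\ \varrho\log(C_0s\mu)+\frac{c(A)}2\log\frac{4C_0^2s^2\mu}{\nu}+\frac{2h}s.$$
\end{theorem}

The proof occupies the rest of this section. The statement is unchanged if $L$, $\mu$ and $\nu$ are scaled together. Also, $L$ is a limit of rational classes $L_1$ with $(1-\eta)L\leq L_1\leq L$, and the hypotheses hold for $L_1$ with $\nu$ replaced by $(1-\eta)\nu$. So we may assume that $L$ is a symmetric, rigidified, ample line bundle.

Let $C'_v$ be the identity component of $\ker(C_v\to Q_v)$. Let $\cG\to X$ be the dilatation of $\cN$ along the preimages of the $C'_v$ in the fibres $\cN_v$ \cite[Section 3.2]{BLR}. It is a smooth group scheme with generic fibre $A$, and $\cG(\cO_v)$ consists of the points of $\cN(\cO_v)$ that reduce into $C'_v$. The fibre $\cG_v$ is an extension of $C'_v$ by $T_v\times U_v$, where $U_v$ is a vector group of dimension
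$$u'_v=u_v+\dim Q_v.$$
After a linear change among the $\partial_j$ with $\alpha_j=0$, the description \eqref{jumps} holds for $\Lie\cG$, with $\dim Q_v$ of these exponents raised to $1$. From now on $\alpha_j$ denotes the new exponents. They still satisfy $\prod_{\alpha_j\neq 0}2\pi\alpha_j\geq1$, by \eqref{alpha}. Put
$$k_v=\frac{r_v}2+u'_v=\frac{f_v}2+\dim Q_v,\qquad k=\sum_vk_v=\frac{c(A)}2+\varrho.$$
The bundle $\omega=(\Lie\cG)^\vee$ has degree at most $h+k$. On a finite cover it contains the Hodge bundle of the semistable model with full rank. That bundle is nef by Griffiths' theorem, so $\omega$ is nef.

Let $m_v$ be the order of the image of $\langle\Sigma\rangle$ in $A(K_v)/\cG(\cO_v)$. By hypothesis, $m_v\leq\#\Phi_v\cdot\#\pi_0(\ker(C_v\to Q_v))$. So the number
$$D_v=\frac{\chi(A)}{m_v\cdot\chi(C'_v)\cdot\on{covol}_q(\Lambda\cap W_v)}$$
satisfies
\begin{equation}\label{Dv}
D_v\geq\delta_v(A)\,\chi(Q_v)/\#\Phi_v.
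\end{equation}
If $k_v=0$ then $D_v=1$. The group $\cG(\cO_v)$ is divisible, so the $m_v$ cosets have torsion representatives. Let $S_v$ be a set of such representatives.

\subsection{Two norms on theta functions}
Let $n$ be a square, divisible by the orders of all points of all the $S_v$. We will let $n$ tend to infinity. Let $K'=\C(X')$ be a sufficiently large finite extension of $K$, depending on $n$, and let $\cA/X'$ be the identity component of the semistable N\'eron model. Give $L$ its canonical metric at each place $w$ of $K'$. We use the following standard properties; see \cite[Chapters II--III]{FC} and \cite{Gub}.

\begin{enumerate}
\item[(M1)] The isomorphisms $[m]^*L\simeq L^{m^2}$ are isometries. The metrized line $L|_x$ has degree $\hh_L(x)$. If $t_x^*L^n\simeq L^n$, then the rigidified isomorphism $t_x^*L^n\simeq L^n\otimes L^n|_x$ is an isometry.
\item[(M2)] On the integral points of $\cA$, the metric of $L$ comes from a line bundle $\cL$ on $\cA$. The same holds for any given translate of $L$, once $K'$ is large enough.
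\item[(M3)] At $w$, let $\tilde G$ be the Raynaud extension, with torus $T$, and let $\on{val}$ be its valuation map to $X_*(T)\otimes\R=NV$. The formal completions of $\tilde G$ and $\cA$ agree. The pull-back of $L$ to $\tilde G$ comes from an ample bundle $M$ on the abelian scheme $\tilde G/T$. Its metric is that of $M$ multiplied by $\exp(-\frac12q(\on{val})-l(\on{val}))$, for a linear form $l$.
\end{enumerate}

Let $\cE=H^0(A_{K'},L^n)$, of dimension $R=n^g\chi(A)$. For $w\mid v$ and $\theta\in\cE$, put
$$\|\theta\|_w=\sup_{A(\overline{K_v})}\|\theta(\cdot)\|,\qquad |\theta|_w=\sup_{S_v+\cG(\overline{\cO_v})}\|\theta(\cdot)\|,$$
where $\overline{\cO_v}$ is the ring of integers of $\overline{K_v}$. Then $|\theta|_w\leq\|\theta\|_w$, with equality if $k_v=0$. The unit balls of the norms $|\cdot|_w$ make $\cE$ a vector bundle on $X'$.

Any two norms over a complete discretely valued field have a common orthogonal basis. Let $e_1,\dots,e_R$ be such a basis at $w$, with $|e_i|_w=1$. We show that $\|e_i\|_w$ is large on average.

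\begin{prop}\label{local}
If $k_v>0$, then
$$\frac1{nR}\sum_{i=1}^R\log\|e_i\|_w\ \geq\ \frac{k_vD_v^{1/k_v}}{12\pi e}-o(1)$$
as $n\to\infty$, uniformly in $K'$ and in $w\mid v$.
\end{prop}

\begin{proof}
Fix $\lambda>0$. Let $\theta$ be a section of $L^n$ which is integral on $\cG$ and has $\|\theta\|_w\leq e^{\lambda n}$. We claim that its reduction $\bar\theta\in H^0(\cG_v,\cL^n)$ lies in a subspace, independent of $\theta$, of dimension at most
\begin{equation}\label{dimension}
(1+o(1))\cdot\frac{(2\pi\lambda n^2)^{r_v/2}\on{covol}_q(\Lambda\cap W_v)}{\Gamma(r_v/2+1)}\cdot\frac{(2\pi\lambda n)^{u'_v}}{u'_v!}\cdot n^{\dim C'_v}\chi(C'_v).
\end{equation}
The three factors come from the three parts of $\cG_v$.

\emph{The torus.} Write $\theta=\sum_\xi\theta_\xi$ for the Fourier expansion on $\tilde G$, indexed by the characters of $T$. Apply Cauchy's inequality on the fibre of $\on{val}$ over a rational point $y$. By (M3), the Gauss norm of $\theta_\xi$ on the formal completion of $\cA$ is at most
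$$\|\theta\|_w\exp\big(\langle\xi+nl,y\rangle+\tfrac n2q(y)\big).$$
The infimum over $y$ is $\|\theta\|_w\exp(-q^*(\xi+nl)/2n)$, where $q^*$ is the dual form. So only the terms with $q^*(\xi+nl)\leq2\lambda n^2$ contribute to $\bar\theta$.

The torus $T_v$ lifts to a formal subtorus of the completion of $\cG$ \cite[Exp.~IX, 3.6]{SGA3}. This subtorus maps into $T$, and acts on $\theta_\xi$ through the restriction of $\xi$. Hence the $T_v$-weights of $\bar\theta$ lie in a fixed ball of radius $n\sqrt{2\lambda}$ for the form dual to $q|_{W_v}$. The number of characters in this ball is asymptotic to the first factor of \eqref{dimension}.

\emph{The vector group.} The invariant vector fields $\partial'_j=t^{\alpha_j}\partial_j$ with $\alpha_j>0$ reduce to a basis of $\Lie U_v$. The group $U_v$ maps to zero in $\cA$, so it acts on $H^0(\cG_v,\cL^n)$, and this action commutes with that of $T_v$. In a local trivialization of $\cL$ on $\cA$, the section $\theta$ is a function of Gauss norm at most $e^{\lambda n}$. The $\partial_j$ do not increase this norm. So $(\partial')^\beta\bar\theta=0$ whenever $\sum\alpha_j\beta_j>\lambda n$. The number of remaining $\beta\in\mathbb N^{u'_v}$ is asymptotic to $(\lambda n)^{u'_v}/(u'_v!\prod_{\alpha_j\neq0}\alpha_j)$. This is at most the second factor of \eqref{dimension}.

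\emph{The abelian part.} Fix a $T_v$-weight. Filter the sections of that weight by the last $\beta$, in a graded order, for which $(\partial')^\beta\bar\theta\neq0$. For this $\beta$ the section $(\partial')^\beta\bar\theta$ is $U_v$-invariant. It is therefore a section of a fixed line bundle on $C'_v$ algebraically equivalent to $M^n$. So each graded piece has dimension at most $n^{\dim C'_v}\chi(C'_v)$. This proves the claim.

By (M1), the claim applies to $t_x^*e_i$ for each $x\in S_v$, provided that $\|e_i\|_w\leq e^{\lambda n}$. The $e_i$ are orthonormal for $|\cdot|_w$, so their reductions are linearly independent in $\bigoplus_{x\in S_v}H^0(\cG_v,\cL^n)$. Multiply \eqref{dimension} by $m_v/R$, and use $r_v+u'_v+\dim C'_v=g$. We find that the proportion of $i$ with $\log\|e_i\|_w\leq\lambda n$ is at most
$$\frac{(2\pi\lambda)^{k_v}}{\Gamma(r_v/2+1)\,u'_v!\,D_v}+o(1)\ \leq\ \left(\frac\lambda{\lambda_0}\right)^{k_v}+o(1),\qquad\lambda_0=\frac{k_vD_v^{1/k_v}}{4\pi e}.$$
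Here we used $\Gamma(a+1)\Gamma(b+1)\geq((a+b)/2e)^{a+b}$. By Fatou's lemma, the average in the proposition is at least
$$\int_0^{\lambda_0}\big(1-(\lambda/\lambda_0)^{k_v}\big)\,d\lambda-o(1)=\frac{k_v}{k_v+1}\lambda_0-o(1).$$
Since $k_v\geq1/2$, we have $k_v/(k_v+1)\geq1/3$.
\end{proof}

\subsection{Comparison of degrees}

\begin{prop}\label{global}
We have $\sum_{k_v>0}k_vD_v^{1/k_v}\leq C_0\,\mu\,(h+k)$.
\end{prop}

\begin{proof}
We first bound $\deg\cE$ from below. Fix a non-zero section $\sigma$ of $L$, and write $n=m^2$. The theta group of $L^n$ acts irreducibly on $\cE$ \cite{Mum}. So $\cE$ has a basis $\sigma_1,\dots,\sigma_R$ consisting of translates of $[m]^*\sigma$ by torsion points. By (M1), each $\sigma_j$ has $\sum_w\log\|\sigma_j\|_w=\sum_w\log\|\sigma\|_w$, which is independent of $n$. At each place,
$$\log|\sigma_1\wedge\dots\wedge\sigma_R|_w\leq\sum_j\log\|\sigma_j\|_w-\sum_i\log\|e_i\|_w.$$
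Sum over $w$ and use Proposition \ref{local}. This gives
\begin{equation}\label{lower}
\frac{\deg\cE}{nR}\geq\frac1{12\pi e}\sum_{k_v>0}k_vD_v^{1/k_v}-o(1).
\end{equation}

For an upper bound, let $b_1\geq\dots\geq b_g\geq0$ be the Harder--Narasimhan slopes of $\omega$. Choose a basis $z_1,\dots,z_g$ of its generic fibre adapted to the filtration, and give $z_i$ the weight $a_i=b_i+\eta$, where $\eta>0$. The exponential map identifies the functions on the completion of $\cG$ along its zero section with $\prod_j\on{Sym}^j\omega$. Filter this algebra by weight. The graded piece of weight $a$ is a direct sum of tensor products of symmetric powers of semistable bundles. These are semistable in characteristic zero, and have slope at most $a$.

Now expand sections at the points $x\in g\Sigma$, and filter $\cE$ by $\min_x\on{ord}_x$. Each such $x$ lies in $S_v+\cG(\cO_v)$ for every $v$, so by (M2) these expansions are integral. Thus the graded piece of $\cE$ of weight $a$ embeds in the sum, over $x$, of the weight $a$ piece above twisted by $L^n|_x$. Its slope is therefore at most
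$$a+n\max_{x\in g\Sigma}\hh_L(x)\leq a+n\mu h.$$
By Theorem \ref{zero}, this piece vanishes for $a>3n\mu\sum a_i$. Letting $\eta\to0$, we get
$$\frac{\deg\cE}{nR}\leq3\mu\deg\omega+\mu h\leq4\mu(h+k).$$
Compare with \eqref{lower}, and note that $48\pi e<C_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fibres}]
Put $y=C_0s\mu$. If $k_v>0$, concavity of the logarithm gives $\log D_v\leq k_v\big(\log y+D_v^{1/k_v}/y-1\big)$. So by Proposition \ref{global},
\begin{equation}\label{logform}
\sum_v\log D_v\leq k\log y+\frac{h+k}s-k\leq\Big(\frac{c(A)}2+\varrho\Big)\log(C_0s\mu)+\frac hs.
\end{equation}
Apply this also to $A^\vee$, with $\Sigma=\{0\}$, all $Q_v=0$, and $1/\nu$ in place of $\mu$:
$$\sum_v\log\delta_v(A^\vee)\leq\frac{c(A)}2\log\frac{C_0s}\nu+\frac hs.$$
By \eqref{Dv} and Lemma \ref{duality}, $\chi(Q_v)\leq2^{f_v}D_v\,\delta_v(A^\vee)$. Adding the two inequalities gives the theorem.
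\end{proof}

\section{An Arakelov inequality relative to a pencil}\label{arakelov-section}

\subsection{Statement}
Let $\pi:X\to\PP^1$ have degree $d$, and let $Y$ be the normalization of $X\times_{\PP^1}X$. It is a possibly disconnected curve with projections $p_1,p_2:Y\to X$. Near $v\in X$, choose coordinates in which $\pi$ is $t=u^{e_v}$. There are $e_v$ points of $Y$ over $(v,v)$, one for each $e_v$-th root of unity $\zeta$. At the point $y=(v,\zeta)$ we have $p_1=u$ and $p_2=\zeta u$. Let $\mathscr R$ be the finite set of such points with $\zeta\neq1$.

Both projections are \'etale at $y\in\mathscr R$, so $C_y(p_1^*A)=C_v(A)=C_y(p_2^*A)$. Thus an element $\phi\in\on{Hom}(p_1^*A,p_2^*A)\otimes\R$ induces an endomorphism $\phi_y$ of $H_1(C_v,\R)$.

The usual Arakelov inequality \cite{Del} bounds $h(A)$ by the number of bad places and the genus of $X$. We replace the genus by a measure of the failure of $A$ to descend along $\pi$.

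\begin{prop}\label{arakelov}
For any $A/K$ and any $\phi\in\on{Hom}(p_1^*A,p_2^*A)\otimes\R$,
$$h(A)\leq3d\,c(A)+2\sum_{y\in\mathscr R}\on{rank}(\phi_y-1).$$
\end{prop}

\subsection{Proof of the inequality}
For subspaces $F,F'$ of a finite-dimensional vector space, put $\on{dist}(F,F')=\dim(F+F')-\dim(F\cap F')$. We need an averaged form of a fact on almost invariant subspaces; compare \cite{KP}.

\begin{lemma}\label{median}
Let a finite group $G$ act semilinearly on a finite-dimensional vector space, and let $F$ be a subspace. There is a $G$-stable subspace $F'$ with
$$\on{dist}(F,F')\leq\frac1{\#G}\sum_{\zeta\in G}\on{dist}(F,\zeta F).$$
\end{lemma}

\begin{proof}
The function $F'\mapsto\sum_\zeta\on{dist}(F',\zeta F)$ is submodular and $G$-invariant. Its largest minimizer $F'$ is therefore $G$-stable. The value at this minimizer is $\#G\cdot\on{dist}(F',F)$, and is at most the value at $F$.
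\end{proof}

\begin{proof}[Proof of Proposition \ref{arakelov}]
Polarize $A$. Let $\mathcal V$ be its first de Rham homology, with Gauss--Manin connection $\nabla$ and flat symplectic form $\psi$. Let $F\subset\mathcal V$ be the Hodge subspace, which is Lagrangian. At each $v$, Deligne's canonical extension, taken after semistable base change, gives a norm on $\mathcal V\otimes K_v$. With the induced norms, $F$ has degree $h(A)$.

Let $\partial$ be the derivation of $K$ extending a non-zero regular vector field on $\PP^1$. Then
$$\Theta(a,b)=\psi(a,\nabla_\partial b)$$
is a symmetric $K$-bilinear form on $F$. Its radical is the kernel of the Higgs field, so it has degree at most $0$ by the semistability of the associated Higgs bundle \cite{Sim}. Let $r$ be the rank of $\Theta$. Its discriminant is a non-zero section of $\det(F/\on{rad})^{-2}$. Hence
\begin{equation}\label{disc}
h(A)\leq\deg(F/\on{rad})=\frac12\sum_v\log\|{\wedge^r}\Theta\|_v.
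\end{equation}

Fix $v$. The operator $\nabla_{u\partial_u}$ preserves the canonical extension, and $\psi$ is integral on it. So $\log\|\Theta\|_v\leq e_v$. Suppose that $\Theta$ has norm at most $1$ on a subspace of $F\otimes K_v$ of codimension $n_v$. Compute the minors of $\Theta$ in an orthonormal basis extending one of that subspace. Each term has at most $2n_v$ factors of norm greater than $1$, so
\begin{equation}\label{minors}
\log\|{\wedge^r}\Theta\|_v\leq2e_vn_v.
\end{equation}

We now find such a subspace. The invariant flat sections span a subspace $V^\gamma\otimes_\R\C((u))$ of $\mathcal V\otimes K_v$. It has codimension $f_v$, and the norm and the connection on it are the standard ones. Let $F_0$ be its intersection with $F\otimes K_v$. The $e_v$-th roots of unity act on $V^\gamma\otimes\C((u))$ by $u\mapsto\zeta u$.

At $y=(v,\zeta)\in\mathscr R$, the homomorphism $\phi$ induces a constant endomorphism of $V^\gamma$ which maps $F_0$ into $\zeta F_0$. It acts on $V^\gamma/W_v$ by $\phi_y$. So it is the identity on a subspace of codimension at most $\on{rank}(\phi_y-1)+f_v$, and
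$$\on{dist}(F_0,\zeta F_0)\leq2\on{rank}(\phi_y-1)+2f_v.$$
Let $F'$ be the stable subspace given by Lemma \ref{median}, and put $F_1=F_0\cap F'\cap F'^\perp$. Since $F_0$ is isotropic, $F_1$ has codimension at most $\on{dist}(F_0,F')$ in $F_0$.

By Galois descent, $F'$ has an orthonormal basis $\epsilon_i$ with coordinates in $\C[[t]]$. The ring $\C[[t]]$ is preserved by $\partial$. For $a\in F_1$ and $b=\sum b_i\epsilon_i\in F_1$, we have $\psi(a,\epsilon_i)=0$, and so
$$\Theta(a,b)=\sum_i b_i\,\psi(a,\partial\epsilon_i).$$
Thus $\Theta$ has norm at most $1$ on $F_1$. The codimension $n_v$ of $F_1$ in $F\otimes K_v$ satisfies
$$e_vn_v\leq e_vf_v+\sum_\zeta\on{dist}(F_0,\zeta F_0)\leq3df_v+2\sum_{\zeta\neq1}\on{rank}(\phi_{(v,\zeta)}-1).$$
Now combine \eqref{disc} and \eqref{minors}.
\end{proof}

\section{Applications to small points and monodromy}\label{applications}

\subsection{The general bound}
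Theorems \ref{main} and \ref{LS} both follow from the next statement. Put $x=2^{17}d$.

\begin{theorem}\label{general}
Let $A/K$ be balanced, of dimension $g$, with $h(A)>0$. Let $\Gamma\subset A(K)$ be a subgroup such that
\begin{equation}\label{hyp}
\mu_+(A,\Sigma)\leq(\#\Sigma)^{-1/g}\quad\text{for every finite non-empty }\Sigma\subset\Gamma.
\end{equation}
Then fewer than $x^{8g}$ points of $\Gamma$ have height at most $h(A)/(g^2x^8)$.
\end{theorem}

\begin{proof}
Write $h=h(A)$ and $c=c(A)$. Suppose that $\Sigma$ is a set of exactly $x^{8g}$ such points, containing $0$.

\emph{The conductor is small.} Apply Theorem \ref{fibres} with all $Q_v=0$, and with $\mu=x^{-8}$, $\nu=1$ and $s=x^4/(8C_0)$. It gives $\frac c2\log16\leq2h/s$. Hence
\begin{equation}\label{conductor}
c\leq2^{13}h/x^4.
\end{equation}

\emph{A decomposition over $Y$.} Take a component $Y_0$ of $Y$ as the base curve. Let $m$ be the common degree of $p_1$ and $p_2$ on it. The product $B=p_1^*A\times p_2^*A$ is balanced, with $h(B)=2mh$ and $c(B)\leq2mc$. Embed $\Gamma$ in $B(\C(Y_0))$ by $P\mapsto(p_1^*P,p_2^*P)$.

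Apply Lemma \ref{HN} to $(B,\Sigma)$ with $\varepsilon=x^{-2}$. We obtain a subvariety $B_1$, with quotient $B_2$, and a set $\Sigma'\subset\Sigma-\Sigma$ whose image lies in $B_1$. As $\chi(B_2)\leq1$ and $\dim B_2\leq 2g$, we have $\#\Sigma'\geq x^{4g}$. By \eqref{hyp} and the lemma,
\begin{equation}\label{slopes}
\begin{aligned}
\mu_+(p_1^*A,\Sigma')&\leq x^{-4},&\qquad\mu_+(B_2^\vee)&\leq x^2,\\
\mu_+(B_1,\Sigma')&\leq x^{-2},&\qquad\mu_+(p_1^*A^\vee)&\leq1.
\end{aligned}
\end{equation}
We ignore $B_1$ or $B_2$ if it is zero. Since $A$ and $B$ are balanced, all four of these varieties have $\mu_-\geq1$. All four have height at most $2mh$ and conductor at most $2mc$. The points of $\Sigma'$ have height at most $8mh/(g^2x^8)$, both in $p_1^*A$ and in $B_1$. So Theorem \ref{fibres} applies to each of the four, with $\mu$ as in \eqref{slopes}, with $\nu=1$, and with $2mh$ in place of $h$. For the two dual varieties we use the set $\{0\}$.

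\emph{Homomorphisms between special fibres.} At $y=(v,\zeta)\in\mathscr R\cap Y_0$ we have $C_y(B)=C_v\times C_v$, and we define
$$\begin{aligned}
F_y&:C_y(p_1^*A)\to C_y(B_2),& a&\mapsto\text{the image of }(a,a),\\
G_y&:C_y(B_1)\to C_y(p_1^*A),& (a,b)&\mapsto a-b.
\end{aligned}$$
The points $p_1^*P$ and $p_2^*P$ have the same specialization at $y$. Hence both maps kill every point of $\langle\Sigma'\rangle$ which specializes into the identity component of the source. Both maps multiply lengths by at most $\sqrt2$.

Let $f_y:C_y(A_1)\to C_y(A_2)$ denote either of the two families. Let $I_y$ be the image of $f_y$, polarized as a subvariety of $C_y(A_2)$. Let $Q_y$ be the same variety polarized as a quotient of $C_y(A_1)$. Then $\chi(Q_y)\geq2^{-\dim I_y}\chi(I_y)$. Let $Q'_y$ be the quotient of $C_y(A_2^\vee)$ by the abelian subvariety whose homology annihilates $H_1(I_y)$. The lattices of $Q'_y$ and $I_y$ pair integrally and non-degenerately, so $\chi(Q'_y)\chi(I_y)\geq1$. Therefore
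$$\chi(Q_y)\,\chi(Q'_y)\geq2^{-\dim I_y}.$$

Put $\varrho=\sum_y\dim I_y$. Apply Theorem \ref{fibres} to $A_1$ with the $Q_y$, and to $A_2^\vee$ with the $Q'_y$, taking $s=x/(4C_0)$. In each row of \eqref{slopes} the two values of $\mu$ have product $x^{-2}$, and both are at most $x^2$. Adding the two inequalities gives
$$-\varrho\log2\ \leq\ -\varrho\log16+2mc\log(x^4/4)+32C_0mh/x.$$
Since $\log8>2$, it follows that
\begin{equation}\label{ranks}
\sum_y\on{rank}f_y=2\varrho\leq8mc\log x+2^{14}mh/x,
\end{equation}
where ranks are taken on real homology. This holds for the $F_y$ and for the $G_y$.

\emph{Approximate descent.} Let $p\in\on{End}(B)\otimes\R$ be the orthogonal projector onto $B_1$. Let $\phi:p_1^*A\to p_2^*A$ be twice its lower left entry. On $H_1(C_v\times C_v,\R)$, let $p_y$ be the induced orthogonal projector, and let $\Delta$ be the orthogonal projector onto the diagonal. Then
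$$p_y-\Delta=p_y(1-\Delta)-(1-p_y)\Delta.$$
The last term has the same rank as $F_y$. The adjoint $(1-\Delta)p_y$ of the first term has the same rank as $G_y$. The lower left entry of $\Delta$ is $1/2$, so
$$\on{rank}(\phi_y-1)\leq\on{rank}F_y+\on{rank}G_y.$$

Carry out this construction on every component of $Y$. The degrees $m$ add up to $d$. By Proposition \ref{arakelov}, \eqref{ranks} and \eqref{conductor},
$$h\ \leq\ dc\,(3+32\log x)+\frac{2^{16}dh}x\ \leq\ \left(\frac{3+32\log x}{16x^3}+\frac12\right)h\ <\ h.$$
This is a contradiction.
\end{proof}

\subsection{Proofs of the results in the introduction}

\begin{proof}[Proof of Theorem \ref{main}]
Replace $L$ by $\chi(L)^{-1/g}L$. By Corollary \ref{simple}, $A$ is balanced and $\Gamma=A(K)$ satisfies \eqref{hyp}. If $h(A)>0$, apply Theorem \ref{general}.

Suppose $h(A)=0$. Being simple and non-constant, $A$ has trivial trace. So the points of height zero form the finite group $T=A(K)_{\on{tors}}$ \cite{Con}. As $h(A)=0$, the variety $A$ becomes constant over a finite Galois extension. The Galois group acts non-trivially on the constant model, by automorphisms which preserve the polarization and fix $T$. Let $\sigma\neq1$ be one of them. Then $\sigma-1$ kills $T$ and multiplies lengths by at most $2$. Let $I$ be its image and $B$ the identity component of its kernel. We get
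$$\frac{\chi(A/B)}{\#(T\bmod B)}\geq4^{-\dim I}\chi(I)\geq4^{-\dim I}.$$
So $1/4\leq\mu_+(A,T)\leq(\#T)^{-1/g}$, that is, $\#T\leq4^g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LS}]
We may assume $h(A)>0$. As $L$ is a line bundle, $\mu_-(A)\geq1$. Let $L'$ be the balanced polarization of Corollary \ref{rebalance}; then $\hh_{L'}\leq\hh_L$. The group $\Gamma=\Z P$ injects into every non-zero quotient of $A_{\bar K}$, so it satisfies \eqref{hyp} for $L'$. By Theorem \ref{general}, some $jP$ with $0\leq j<x^{8g}$ has height greater than $h(A)/(g^2x^8)$. Thus
\[\hh_L(P)\geq\frac{h(A)}{g^2x^{16g+8}}\geq x^{-25g}h(A).\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{torsion}]
For $K$-simple $A$ this follows from Theorem \ref{main}. Otherwise, choose a proper non-zero abelian subvariety $B$ over $K$. Both $B$ and $A/B$ have trivial trace, and $\#A(K)_{\on{tors}}\leq\#B(K)_{\on{tors}}\cdot\#(A/B)(K)_{\on{tors}}$. Now use induction on $g$.
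\end{proof}

\begin{proof}[Proof of Corollary \ref{monodromy}]
The congruence passes to abelian subvarieties, whose lattices are saturated. So we may assume that $A$ is $K$-simple with non-trivial monodromy. Then $A$ has trivial trace. Let $\Lambda=H_1(A_x,\Z)$, of rank $2g$. The space $\Lambda\otimes\Q$ has no invariants, since $A(K)_{\on{tors}}$ is finite. Being self-dual, it has no coinvariants.

Hence each $\mathscr I^j\Lambda$ is a lattice, and defines an abelian variety isogenous to $A$ over $K$. The monodromy acts trivially on $\mathscr I^{j-1}\Lambda/\mathscr I^j\Lambda$, so this is a group of rational torsion points on that variety. By Corollary \ref{torsion},
\[n^{2g}\leq[\Lambda:\mathscr I^m\Lambda]\leq(2^{17}d)^{8gm}.\qedhere\]
\end{proof}

\subsection{Sharpness of results}\label{sharp}

\begin{example}
Let $a_1,\dots,a_{2g}\in\C$ be distinct, and let $A/\C(t)$ be the Jacobian of $y^2=(z-t)\prod_i(z-a_i)$. Its monodromy is Zariski-dense in $Sp_{2g}$ (see \cite[Chapter 10]{KS}), so $A$ is simple and non-constant. It has $4^g$ rational points of order dividing $2$. Thus the count in Theorem \ref{main} must be exponential in $g$, even for $d=1$.
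\end{example}

\begin{example}
For $n\geq3$, the modular curve $X(n)$ has gonality $d\leq n^3$. The $g$-th power of its universal elliptic curve has $n^{2g}\geq d^{2g/3}$ rational torsion points. With the previous example and Corollary \ref{torsion}, this determines the order of growth in the geometric torsion conjecture. In dimension $g$ and gonality at most $d$, the logarithm of the largest possible order of the torsion subgroup lies between two absolute positive multiples of $g\log2d$.
\end{example}

We do not know whether the factor $g^2$ in Theorem \ref{main} is needed, or whether the constant in Theorem \ref{LS} must be exponential in $g$. Our argument also depends on theta functions, and so says nothing about the representations of higher weight considered in \cite{Litt}. This leaves the following question.

\begin{question}
Let $\mathbb V$ be a polarizable integral variation of Hodge structure of rank $r$ on a dense open subset $U\subset X$, with Hodge types $(p,w-p)$ for $0\leq p\leq w$. Suppose $H^0(U,\mathbb V)=0$. Is
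$$\#H^0(U,\mathbb V\otimes\Q/\Z)\leq(2d)^{C(w)\,r}$$
for a constant $C(w)$ depending only on $w$?
\end{question}

\end{document}
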